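# The full twist is categorically diagonalizable except in types E₇, E₈, H₃ and H₄

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elias and Hogancamp conjectured that the full twist complex of Soergel bimodules is categorically diagonalizable for every finite Coxeter group, and proved this in type A. We settle the conjecture. A two-sided cell has an eigenmap if and only if it is not exceptional. Hence the full twist is diagonalizable if and only if the group has no factor of type $E_7$, $E_8$, $H_3$ or $H_4$. We also prove their conjecture on the half twist in all types. For the Serre functor of category $\mathcal O$, we show that Mazorchuk's natural transformations can be realized over the polynomial ring for all non-exceptional cells, and do not exist for the exceptional ones.

## 1. Introduction

Let $(W,S)$ be a finite Coxeter system with real geometric representation $V$. Put $R=\operatorname{Sym}V^*$, with $V^*$ in degree 2. Let $\mathcal S$ be the category of Soergel bimodules, with unit $\mathbb 1=R$ and indecomposables $B_w$, and let $K=K^b(\mathcal S)$. Juxtaposition denotes tensor product, $(1)$ is the grading shift with $M(1)_k=M_{k+1}$, and $[1]$ is the homological shift.

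The complexes $F_s=[B_s\to\mathbb 1(1)]$, with $B_s$ in degree 0, give Rouquier complexes $F_w$. Put $\mathrm{HT}=F_{w_0}$ and $\mathrm{FT}=\mathrm{HT}^2$.

Order the two-sided cells so that $\{w_0\}$ is lowest. For a cell $\lambda$, let $a=a(\lambda)$ be the value of Lusztig's function, and put
$$c=c(\lambda)=a(w_0\lambda),\qquad \Sigma_\lambda=\mathbb 1(2c-2a)[-2c],\qquad \mathcal S_\lambda=\mathcal S_{\le\lambda}/\mathcal S_{<\lambda}.$$
A morphism $\alpha:\Sigma_\lambda\to\mathrm{FT}$ is a **$\lambda$-equivalence** if $\alpha B_w$ is invertible in $K^b(\mathcal S_\lambda)$ for all $w\in\lambda$ [EH2].

A **diagonalization** of $\mathrm{FT}$ [EH1] consists of finitely many maps $\alpha_i:\Sigma_i\to \mathrm{FT}$, each $\Sigma_i$ a finite sum of shifts of $\mathbb 1$, and nonzero orthogonal idempotent complexes $\mathbf P_i\in K^-(\mathcal S)$. One requires that $\mathbb 1$ be homotopy equivalent to a filtered complex with subquotients $\mathbf P_i$, and that
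$$\operatorname{Cone}(\alpha_i)\mathbf P_i\simeq0\simeq\mathbf P_i\operatorname{Cone}(\alpha_i).$$

### Previous results

Elias and Hogancamp [EH2] conjectured for every $W$ that Theorem 1 below holds, that every cell has a $\lambda$-equivalence, and that $\mathrm{FT}$ is diagonalizable. They proved this in type A. Elias and Jensen [EJ] proved a modular version in type $C_2$. Diagonalizability in type B is listed as open in [Ca].

For Weyl groups, analogues of Theorem 1 in category $\mathcal O$ are known [BFO, Lo, Ma]. Theorem B of Mazorchuk [Ma] asserts that analogues of the $\lambda$-equivalences exist in category $\mathcal O$ for all cells. He leaves open their existence over the polynomial ring.

### New results

There are six **exceptional** cells in irreducible finite Coxeter groups. The family of each consists of two representations of equal dimension [Lu2, GP].

| Type | Dimension | $(a,c)$ | $\ell(w_0)$ |
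|---|---|---|---|
| $H_3$ | 4 | (3,3) | 15 |
| $H_4$ | 16 | (3,18), (18,3) | 60 |
| $E_7$ | 512 | (11,11) | 63 |
| $E_8$ | 4096 | (11,26), (26,11) | 120 |

A cell of a reducible group is exceptional if one of its factors is. All other cells are **ordinary**. Let $\sigma$ be the involution of Mathas recalled in (F4).

**Theorem 1.** For every $W$ and $w\in\lambda$, the minimal complex of $\mathrm{HT}\,B_w$ lies in degrees $0,\dots,c$. Its term in degree $c$ is $B_{\sigma(w)}(c-a)$. All other terms lie in $\mathcal S_{<\lambda}$.

**Theorem 2.** A $\lambda$-equivalence exists if and only if $\lambda$ is ordinary. In that case there is one, $\alpha_\lambda$, which is not a $\mu$-equivalence for any $\mu\ne\lambda$.

**Theorem 3.** $\mathrm{FT}$ has a diagonalization if and only if $W$ has no factor of type $E_7,E_8,H_3,H_4$. In that case the $\alpha_\lambda$ belong to a diagonalization. The product of their cones, in any order, is contractible, and no proper subproduct is.

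For a Weyl group, let $\mathbb S$ be the Serre functor of $D^b(\mathcal O_0)$. Write $\theta_x$ for the indecomposable projective functors and $L_y$ for the simple modules.

**Theorem 4.** (a) Let $d\in\lambda$ be a Duflo involution. In the graded derived category, there is a natural transformation $\mathbb S\to\mathrm{Id}(2a-2c)[2c]$ that commutes with grading shift and is invertible on $\theta_dL_d$ if and only if $\lambda$ is ordinary. In that case $\alpha_\lambda$ induces one, and it is invertible on all $\theta_xL_y$ with $x,y\in\lambda$.

(b) In the ungraded derived category, let $\mathcal D_c$ be the thick subcategory generated by the $\theta_xL_y$ with $x,y$ in a common cell $\lambda$ satisfying $c(\lambda)=c$. If $M\neq0$ and $\mathbb SM\cong M[n]$, then $n=2c$ and $M\in\mathcal D_c$ for some $c$. The converse holds when all cells with $c(\lambda)=c$ are ordinary.

Thus [Ma, Theorem B] fails for three cells in types $E_7$ and $E_8$. Part (b) proves the classification of Calabi–Yau objects proposed in [Ma, Conjecture C], up to shifts and direct summands. We use no results of [Ma].

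We do not claim that the $\alpha_\lambda$ lift to the Drinfeld centre, or that the diagonalization is tight in the sense of [EH1].

### Method

Serre duality gives a fundamental class in Hochschild homology with coefficients in $\mathrm{FT}$. We act on it by a polynomial of degree $c$ in deformation classes and by a polynomial of degree $a$ in $V^*$, and take a categorical trace. This gives a map $\Sigma_\lambda\to\mathrm{FT}$. Its eigenvalue on $\lambda$ is a sign-twisted pairing between the special representations of $\lambda$ and $w_0\lambda$, and we show that this pairing is nonzero for ordinary cells. The obstruction for exceptional cells is a separate sign computation, in Section 4.

## 2. Quoted facts

We write $\operatorname{Hom}^k$ for bimodule maps of degree $k$, and $\operatorname{Hom}^\bullet$ for the sum over $k$.

**(F1) Soergel bimodules** [So, EW1, EW2]. The class of $B_w$ is the Kazhdan–Lusztig element $b_w$, and $(1)$ corresponds to $v$. Graded Hom spaces are free over $R$. The space $\operatorname{Hom}^k(B_x,B_y)$ vanishes unless $k\geq0$ and $k\equiv\ell(x)+\ell(y)\pmod 2$. Its dimension is $\delta_{xy}$ for $k=0$, and the symmetrized coefficient $\mu(x,y)$ for $k=1$. So each two-sided cell is connected by nonzero degree-one maps between its members.

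The category $\mathcal S$ is pivotal, with $B_w^\vee=B_{w^{-1}}$. A circle coloured $s$ around $f\in R$ evaluates to $f-s(f)$. The *flip*, which exchanges the two $R$-actions, reverses products, sends $B_w$ to $B_{w^{-1}}$ and fixes $\mathrm{HT}$. The contravariant *duality* fixes $B_w$ and sends $\mathrm{HT}$ to $\mathrm{HT}^{-1}$.

**(F2) Cells** [Lu1, Chapters 11, 14, 15]. If $\mu<\lambda$, then $a(\mu)>a(\lambda)$ and $c(\mu)<c(\lambda)$. Multiplication by $w_0$ reverses the cell preorders, and inversion preserves two-sided cells. Within a two-sided cell, $x\le_Ly$ implies $x\sim_Ly$, and likewise on the right. Moreover:

- If $B_z(k)$ is a summand of $B_xB_y$, then $z\le_Rx$, $z\le_Ly$, $|k|\le a(z)$, and $k\equiv\ell(x)+\ell(y)+\ell(z)\pmod2$.
- Let $d$ be the Duflo involution of a left cell $\Gamma\subset\lambda$, and let $z\in\lambda$. Then $B_z(\pm a)$ occurs in $B_wB_d$ exactly when $w=z\in\Gamma$, and then it occurs once.
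- $\operatorname{Hom}^k(\mathbb 1,B_z)$ and $\operatorname{Hom}^k(B_z,\mathbb 1)$ vanish for $k<a(z)$. For $k=a(z)$ they have dimension 1 if $z$ is a Duflo involution, and 0 otherwise.

**(F3) Relative hard Lefschetz** [EW2]. Let $\rho\in V^*$ be dominant regular. Multiplication by $\rho^k$ in the middle of $B_xB_y$ induces an isomorphism from the multiplicity space of $B_z(k)$ to that of $B_z(-k)$.

**(F4) Rouquier complexes.** The minimal complex of $\mathrm{HT}$ has only summands $B_y(i)$ in degree $i$ [EW1, Theorem 6.9]. By Kazhdan–Lusztig inversion their multiplicity is $\dim\operatorname{Hom}^i(\mathbb 1,B_{w_0y})$, so $i\ge c(y)$. We always use this complex for $\mathrm{HT}$ and its tensor square for $\mathrm{FT}$.

By [Mat], there is an involution $\sigma$ of $W$ preserving left cells such that, for $w\in\lambda$,
$$[\mathrm{HT}]\,b_w\equiv(-1)^cv^{c-a}b_{\sigma(w)}\quad\text{modulo lower cells.}$$
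By [LW], the graded Hom complex from $F_x$ to $F_{y^{-1}}^{-1}$ is homotopy equivalent to $R$ if $x=y$, and to $0$ otherwise.

**(F5) Special representations** ([Lu2], [GP, §§6.5, 9.2], [Ge, §5]). The family of $\lambda$ has exactly one member $E_\lambda$ that occurs in $\operatorname{Sym}^aV$. For a left cell $\Gamma\subset\lambda$, let $[\Gamma]$ be the subquotient of $\mathbb R[W]$ with basis $b_w$, $w\in\Gamma$, where $b_s=1+s$.

The constituents of $[\Gamma]\otimes\mathrm{sgn}$ lie in the family of $\lambda$, and $E_\lambda$ occurs once. The constituents of $[\Gamma]$ lie in the family of $w_0\lambda$. If $\lambda$ is ordinary, then
$$E_{w_0\lambda}\cong E_\lambda\otimes\mathrm{sgn},\qquad \ell(x)\equiv a\pmod 2\quad(x\in\Gamma\cap\Gamma^{-1}).\tag{1}$$
To see the congruence, let $\chi$ be the Hecke character of $E_\lambda$ and $H_x$ the standard basis element. The extreme coefficient of $\chi(H_x)$, in degree $\pm a$, is nonzero [Ge, §5]. For ordinary cells, $v^{\ell(x)}\chi(H_x)$ involves only even powers of $v$.

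**(F6) Koszul self-duality** ([BGS] for Weyl groups, [Mak, §2] in general). Put
$$B=\bigoplus_wB_w,\qquad\Lambda=\operatorname{End}^\bullet(B),\qquad A=\Lambda/\mathfrak m\Lambda,$$
where $R$ acts on $B$ from the left and $\mathfrak m=R_{>0}$. Let $e_w$ be the idempotents and $L_w$ the simple right $A$-modules. Then $A\cong A^{\mathrm{op}}$ is Koszul. There is a graded algebra isomorphism
$$\operatorname{Ext}_A^\bullet\Big(\bigoplus L_w,\bigoplus L_w\Big)\cong A,\qquad \mathrm{id}_{L_w}\mapsto e_{w'},\quad w'=w_0w^{-1}.$$
In particular $A$ has finite global dimension.

## 3. The half twist

**Proof of Theorem 1.** Let $T$ be the autoequivalence $\mathrm{HT}(a-c)[c]\otimes-$ of $K^b(\mathcal S_\lambda)$. By (F2) and (F4), a summand $B_z(j)$ in homological degree $i$ satisfies
$$j\ge i\ge0\ \text{ in }TB_w,\qquad j\le i\le0\ \text{ in }T^{-1}B_w.\tag{2}$$
Let $K_{\ge m}$ be the triangulated subcategory of complexes that can be represented using only summands $B_z(j)$ with $j\ge m$.

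By (F1), the summands of $TB_w$ with $j\ge1$ form a subcomplex $Y_w$. The quotient lies in degree 0 by (2), so it is $B_{\sigma(w)}$ by Mathas's formula. We obtain a triangle
$$T^{-1}Y_w\to B_w\to T^{-1}B_{\sigma(w)}\to.$$
Let $m$ be maximal such that $T^{-1}B_w\in K_{\ge m}$ for all $w\in\lambda$. Then $T^{-1}Y_w\in K_{\ge m+1}$. The triangle gives $m\ge\min(0,m+1)$, so $m\ge0$. By (2), the minimal complex of $T^{-1}B_w$ has only terms with $i=j=0$. Its class is $b_{\sigma(w)}$. Hence $T^{\pm1}B_w\cong B_{\sigma(w)}$.

It follows that the minimal complex $C$ of $\mathrm{HT}\,B_w$ in $K$ has exactly one summand in the cell $\lambda$, namely $B_{\sigma(w)}(c-a)$ in degree $c$. Let $n\ge c$ be the top degree of $C$, and suppose $B_z(j)$ is a summand of $C^n$ with $z<\lambda$. Its inclusion is nonzero in $K$ by minimality. Hence
$$\operatorname{Hom}_K(\mathrm{HT}^{-1}B_z(j)[-n],B_w)\neq0.$$
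By induction on the cell and duality, the source lies in degrees $\ge n-c(z)>0$. This is a contradiction. So $n=c$, and $C^c$ is as claimed. ∎

The flip gives the same statement for $B_w\mathrm{HT}$. In particular, $\mathrm{FT}\,B_w\cong\Sigma_\lambda B_w\cong B_w\mathrm{FT}$ in $K^b(\mathcal S_\lambda)$. In $K$, the remaining terms of these minimal complexes lie in lower cells and in degrees $<2c$.

The next lemma is known; see [EH3].

**Lemma 5.** The functor $\gamma=\mathrm{HT}\otimes-\otimes\mathrm{HT}^{-1}$ preserves $\mathcal S$. On $\mathcal S$ it is isomorphic to twisting both $R$-actions by $w_0$. Hence $\mathrm{FT}\,X\cong X\,\mathrm{FT}$, naturally in $X\in\mathcal S$.

*Proof.* We have $\gamma(F_s)\cong F_{w_0sw_0}$. The object $B_s$ is the cone of the nonzero map $\mathbb 1(1)[-1]\to F_s$, which is unique up to scalar. So $\gamma(B_s)\cong B_{w_0sw_0}$, and $\gamma$ preserves $\mathcal S$. We may therefore compute $\gamma$ on $\mathcal S$ by taking cohomology of complexes of bimodules. The only cohomology of $\mathrm{HT}^{\pm1}$ is the twisted bimodule $R_{w_0}(\mp\ell(w_0))$. ∎

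## 4. The obstruction

Let $\mathcal C=\mathcal C_0\oplus\mathcal C_1$ be the complexification of $\operatorname{End}^\bullet(\bigoplus_{w\in\lambda}B_w)$ modulo degrees $\ge2$. Maps factoring through lower cells have degree $\ge2$. So $T$, and its right-handed version $U$, induce graded automorphisms of $\mathcal C$. These are defined up to *inner* automorphisms $\operatorname{Ad}(u)$, where $u\in\mathcal C_0^\times=(\mathbb C^\times)^\lambda$.

**Proposition 6.** If $\lambda$ is exceptional, then $T^2$ and $U^2$ are not inner. In particular, there is no $\lambda$-equivalence.

*Proof.* We may assume $W$ irreducible. For a product $\lambda_1\times\lambda_2$ with $\lambda_1$ exceptional, restrict $T^2$ to the idempotents in $\lambda_1\times\{x\}$ for a fixed $x\in\lambda_2$.

In each case of the table, $w_0=-1$ on $V$ and $\ell(w_0)+a+c$ is odd. The coefficient of $b_z$ in $[\mathrm{HT}]b_w$ involves only powers of $v$ congruent to $\ell(w_0)+\ell(w)+\ell(z)$ modulo 2. Hence $\sigma$ reverses the parity of length on $\lambda$. For $p=\sum_{w\in\lambda}(-1)^{\ell(w)}e_w$ this says
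$$T(p)=-p.$$

Let $G$ be a graded automorphism of $\mathcal C$ with $G^2=\operatorname{Ad}(u)$. Then $\operatorname{Ad}(G(u))=\operatorname{Ad}(u)$. Since $\mathcal C$ is connected,
$$\nu(G):=G(u)/u$$
is a nonzero scalar, independent of the choice of $u$. It is invariant under conjugating $G$. It is also unchanged if $G$ is replaced by $\operatorname{Ad}(t)G$: then $u$ is replaced by $tG(t)u$, and $G$ fixes $tG(t)$.

The flip conjugates $T$ to $U$, up to inner automorphisms. So if one of $T^2,U^2$ is inner, then both are, and $\nu(T)=\nu(U)$. Suppose that $T^2=\operatorname{Ad}(u)$.

Multiplication by $(\sqrt{-1})^k$ in degree $k$ identifies a graded bimodule with its twist by $w_0=-1$. By Lemma 5, $\gamma$ therefore induces an automorphism $\zeta$ that is the identity on $\mathcal C_0$ and a square root of $-1$ on $\mathcal C_1$. It commutes with $T$, and $\zeta^2=\operatorname{Ad}(p)$.

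Since $T\cong U\gamma$, we may take $U=T\zeta^{-1}$. Then $U^2=\operatorname{Ad}(up)$, and
$$\nu(U)=\frac{T(u)T(p)}{up}=-\nu(T).$$
This is a contradiction. Finally, a $\lambda$-equivalence would give $T^2\cong\mathrm{Id}$ on $\mathcal S_\lambda$, making $T^2$ inner. ∎

This sign should be compared with the nontrivial associator that Ostrik [Os] found for the exceptional cells of Weyl groups.

## 5. Construction of the eigenmaps

Fix a cell $\lambda$, a left cell $\Gamma\subset\lambda$ and its Duflo involution $d$. Choose nonzero maps
$$\eta:\mathbb 1\to B_d(a),\qquad\varepsilon:B_d(-a)\to\mathbb 1.$$
Call sums of shifts of the $B_z$ with $c(z)<c$ *negligible*. They form a tensor ideal containing $\mathcal S_{<\lambda}$. Let $\mathcal S'$ be the quotient of $\mathcal S$ by this ideal.

Let $w\in\Gamma$. By (F2), the evaluation $B_w^\vee B_w\to\mathbb 1$ factors in $\mathcal S'$ through $\varepsilon$. The zigzag identity then shows that $B_w\varepsilon$ is split surjective in $\mathcal S'$. The same holds in $\mathcal S$, because $\operatorname{End}^0(B_w)=\mathbb R$. By duality and the flip, $B_w\eta$ and $\eta B_d$ are split injective. In particular $\eta\neq0$ in $\mathcal S'$.

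### 5.1. A test for $\lambda$-equivalences

By (F4), the terms $\mathrm{FT}^k$ with $k<2c$ are negligible. In $K^b(\mathcal S')$ consider
$$\mathrm{FT}\xrightarrow{\ \eta\,\mathrm{FT}\ }B_d(a)\,\mathrm{FT}\cong B_d(2c-a)[-2c].\tag{3}$$
Represent this morphism by a bimodule map $\pi:\mathrm{FT}^{2c}\to B_d(2c-a)$. Here and below, a superscript $k$ or $2c$ on $\mathrm{FT}$ denotes homological degree.

**Lemma 7.** For a chain map $\alpha:\Sigma_\lambda\to\mathrm{FT}$, the following are equivalent:

1. $\alpha$ is a $\lambda$-equivalence.
2. $B_w\alpha$ is invertible in $K^b(\mathcal S_\lambda)$ for all $w\in\lambda$.
3. The element $\pi\alpha\in\operatorname{Hom}^a(\mathbb 1,B_d)=\mathbb R\eta$ is nonzero.

*Proof.* By Theorem 1, $\alpha B_w$ is identified with a scalar endomorphism of $B_w$, both in $K^b(\mathcal S_\lambda)$ and in $K^b(\mathcal S')$. So it is invertible or zero. Apply naturality to a nonzero map $B_x\to B_y(1)$ within the cell. Since $\mathrm{FT}$ is invertible, $\alpha B_x=0$ if and only if $\alpha B_y=0$. By connectedness, condition 1 means $\alpha B_d\ne0$. Likewise condition 2 means $B_d\alpha\neq0$.

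By (3), $\pi\alpha$ is $(B_d\alpha)\circ\eta$ followed by an isomorphism. So conditions 2 and 3 are equivalent. If $\pi\alpha\ne0$, then $(\pi\alpha)B_d\neq0$, so $\alpha B_d\ne0$. Thus 2 implies 1, and the flip gives the converse. ∎

### 5.2. Traces

For $Y\in\mathcal S$, let $\Phi(Y)=\operatorname{Hom}^\bullet(B,BY)$. This is a module over $\Lambda^e=\Lambda\otimes_R\Lambda^{\mathrm{op}}$. It is projective on each side, and $\Phi(Y)\otimes_\Lambda\Phi(Y')\cong\Phi(YY')$. Put
$$\mathcal T(Y)=\Phi(Y)/[\Lambda,\Phi(Y)].$$
Every homogeneous map $\kappa:X\to XY$ with $X\in\mathcal S$ has a class in $\mathcal T(Y)$. Closing up $X$ on the left gives
$$\operatorname{Tr}(\kappa):\ \mathbb 1\to X^\vee X\xrightarrow{X^\vee\kappa}X^\vee XY\to Y.$$
By pivotality this defines $\operatorname{Tr}:\mathcal T(Y)\to\operatorname{Hom}^\bullet(\mathbb 1,Y)$, naturally in $Y$. The circle formula in (F1) gives
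$$\operatorname{Tr}(f\cdot B_s\kappa)=\operatorname{Tr}((f-sf)\cdot\kappa)\qquad(f\in R).\tag{4}$$
We identify the degree-zero part $\mathcal T(\mathbb 1)_0$ with $\mathbb R[W]$ by sending $\mathrm{id}_X$ to $[X]|_{v=1}$.

**Lemma 8.** For $\kappa\in\mathcal T(B_d)_{-a}$, the element $\varepsilon_*\kappa\in\mathbb R[W]$ is supported on $\Gamma$ and on cells below $\lambda$. Let $\overline{\varepsilon_*\kappa}$ be its image in $[\Gamma]$. There is a nonzero $W$-equivariant pairing $q:R_{2a}\otimes[\Gamma]\to\mathrm{sgn}$ such that
$$\operatorname{Tr}(f\kappa)=q(f,\overline{\varepsilon_*\kappa})\,\eta.$$

*Proof.* Let $\mathcal T^<\subset\mathcal T(B_d)_{-a}$ be spanned by the classes of maps $X\to XB_d$ with $X\in\mathcal S_{<\lambda}$. By cyclicity it contains the class of every map factoring through $\mathcal S_{<\lambda}$. By (F1) and (F2), the quotient by $\mathcal T^<$ is spanned by the inclusions $\kappa_w:B_w(a)\to B_wB_d$ for $w\in\Gamma$.

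Since $B_w\varepsilon$ splits, $\varepsilon_*\kappa_w$ is a nonzero multiple of $b_w$. Also $\varepsilon_*\mathcal T^<$ is supported on lower cells. So $\varepsilon_*$ identifies the quotient with $[\Gamma]$.

For $\kappa\in\mathcal T^<$ and $f\in R_{2a}$, the map $\operatorname{Tr}(f\kappa):\mathbb 1\to B_d(a)$ factors through lower cells. It vanishes by (F2). This defines $q$. Equation (4) becomes $q(f,sm)=-q(sf,m)$.

In $\mathcal S'$, the coevaluation $\mathbb 1\to B_dB_d$ is $\eta$ followed by an inclusion of the summand $B_d(a)$. The adjoint of $\kappa_d$ is nonzero there, so it is a projection onto the summand $B_d(-a)$. By (F3), $\operatorname{Tr}(\rho^a\kappa_d)\neq0$. ∎

By (F5), $q$ is nonzero on the unique constituent $E_\lambda\otimes\mathrm{sgn}$ of $[\Gamma]$. It pairs this constituent with the $E_\lambda$-component of $R_{2a}$, and vanishes on all other components.

We now need a cycle in $\mathcal T(\mathrm{FT}^{2c})$ whose image in $[\Gamma]$ is a nonzero element of that constituent.

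### 5.3. Serre duality and the fundamental class

The next lemma is known in various forms [BBM, MS, Sa]. We prove the form we need.

**Lemma 9.** In $D(\Lambda^e)$ we have $\Phi(\mathrm{FT}^{-1})\cong\operatorname{Hom}_R(\Lambda,R)$ and $\Phi(\mathrm{FT})\cong\operatorname{RHom}_{\Lambda^e}(\Lambda,\Lambda^e)$.

*Proof.* Write $\underline{\operatorname{Hom}}$ for graded Hom complexes. We have $\mathrm{HT}^{-1}F_w\cong F_{w^{-1}w_0}^{-1}$. So by (F4), both $\underline{\operatorname{Hom}}(\mathrm{FT},F_w)$ and $\underline{\operatorname{Hom}}(F_w,\mathbb 1)$ are equivalent to $R$ for $w=e$, and to $0$ otherwise. Hence composition
$$\underline{\operatorname{Hom}}(Y,\mathbb 1)\otimes_R\underline{\operatorname{Hom}}(\mathrm{FT},Y)\to\underline{\operatorname{Hom}}(\mathrm{FT},\mathbb 1)\simeq R$$
is a perfect pairing for $Y=F_w$. The $F_w$ generate $K$, so it is perfect for all $Y\in K$.

Take $Y=BB^\vee$, and use adjunction and Lemma 5. The cohomology of $\Phi(\mathrm{FT}^{-1})$ is then the bimodule $\operatorname{Hom}_R(\Lambda,R)$, in degree 0.

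The minimal resolution of $\Lambda$ over $\Lambda^e$ reduces modulo $\mathfrak m$ to that of $A$ over $A^e$. It is therefore finite. Consequently
$$\operatorname{RHom}_{\Lambda^e}(\Lambda,\Lambda^e)\otimes^L_\Lambda\operatorname{Hom}_R(\Lambda,R)\cong\operatorname{RHom}_{\Lambda^e}(\Lambda,\operatorname{End}_R\Lambda)\cong\Lambda.$$
This gives the second isomorphism. ∎

For a complex $M$ of $\Lambda^e$-modules put $\mathrm{HH}(M)=M\otimes^L_{\Lambda^e}\Lambda$. The ring $\mathrm{HH}^\bullet(\Lambda/R)=\operatorname{Ext}^\bullet_{\Lambda^e}(\Lambda,\Lambda)$ acts on its cohomology, naturally in $M$. By Lemma 9, $\mathrm{HH}(\Phi(\mathrm{FT}))\cong\operatorname{RHom}_{\Lambda^e}(\Lambda,\Lambda)$. Let $\omega$ be the class corresponding to the identity.

Let $D$ be the bounded derived category of finite-dimensional graded right $A$-modules. The category $K$ acts on it by $N\cdot Y=N\otimes_\Lambda\Phi(Y)$. For $N,N'\in D$ and $M=\operatorname{Hom}_{\mathbb R}(N',N)$, there are natural isomorphisms
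$$\operatorname{RHom}_A(N'\cdot\mathrm{FT},N)\cong\operatorname{RHom}_{\Lambda^e}(\Phi(\mathrm{FT}),M)\cong\mathrm{HH}(M)\cong N\otimes^L_AN'^*\cong\operatorname{RHom}_A(N,N')^*.$$
The second one is $\varphi\mapsto\varphi_*\omega$. For $N=N'$, evaluation at $\mathrm{id}_N$ is the functional $\operatorname{str}$ on $H^0\mathrm{HH}(\operatorname{End}_{\mathbb R}N)$ induced by the supertrace.

Thus $-\cdot\mathrm{FT}$ is the inverse Serre functor of $D$, with Serre trace
$$\operatorname{tr}_N(\varphi)=\operatorname{str}(\varphi_*\omega)\qquad(\varphi:N\cdot\mathrm{FT}\to N).$$
An even Hochschild class $h$ induces a graded endomorphism $h_N$ of each $N\in D$. It acts on $N\otimes_A^LN^*$ by $h_N\otimes1$. So for $\varphi$ of the opposite bidegree,
$$\operatorname{str}(\varphi_*(h\omega))=\operatorname{tr}_N(h_N\varphi).\tag{5}$$

By adjunction, $(L_y\cdot B_z)e_x$ is the dual of the graded multiplicity space of $B_y$ in $B_xB_{z^{-1}}$. In particular, negligible objects annihilate $L_y$ when $c(y)\geq c$.

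### 5.4. Cycles from the deformation $\Lambda$ of $A$

We use the Kodaira–Spencer classes of this deformation; compare [BLPPW]. Choose a homogeneous $R$-basis of $\Lambda$. For $t\in V$, let $\nabla_t$ differentiate coefficients along $t$. Then
$$k_t(x,y)=\nabla_t(xy)-\nabla_t(x)\,y-x\,\nabla_t(y)$$
is an $R$-bilinear Hochschild 2-cocycle of internal degree $-2$. Its class does not depend on the basis. Cup products give classes $k_g\in\mathrm{HH}^{2c}(\Lambda/R)$ of internal degree $-2c$, for $g\in\operatorname{Sym}^cV$.

Let $\iota:\mathrm{FT}^{\ge2c}\to\mathrm{FT}$ be the subcomplex of terms in degrees $\geq 2c$. The quotient lies in degrees $<2c$, and so does its Hochschild homology. Hence $k_g\omega$ lifts to a class
$$\tilde z_g\in H^{2c}\,\mathrm{HH}(\Phi(\mathrm{FT}^{\ge2c})),$$
which we choose linearly in $g$. Passing from the derived to the ordinary tensor product gives an element $z_g\in\mathcal T(\mathrm{FT}^{2c})_{-2c}$ killed by the differential. Since $\operatorname{Tr}$ is natural, every $f\in R_{2a}$ gives a chain map
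$$\alpha_{f,g}=\operatorname{Tr}(fz_g):\Sigma_\lambda\to\mathrm{FT}.$$

Regard $\delta=\varepsilon\pi$ as a chain map $\mathrm{FT}^{\ge2c}\to\mathbb 1(2c)[-2c]$, and put $m_g=\delta_*z_g\in\mathbb R[W]$. By Lemma 8, $m_g$ has an image $\bar m_g\in[\Gamma]$, and
$$\pi\alpha_{f,g}=q(f,\bar m_g)\,\eta.\tag{6}$$

To compute $m_g$, use the Euler pairing $\langle b_w,N\rangle=\sum_i(-1)^i\dim H^i(N)e_w$.

**Lemma 10.** Let $N\in D$, and suppose $\varphi:N\cdot\mathrm{FT}\to N(2c)[-2c]$ satisfies $\varphi\circ(N\cdot\iota)=N\cdot\delta$. Then $\operatorname{tr}_N(k_g\varphi)=\langle m_g,N\rangle$.

*Proof.* By (5), the left side is $\operatorname{str}(\varphi_*\iota_*\tilde z_g)=\operatorname{str}((N\cdot\delta)_*\tilde z_g)$. This is the supertrace on $N$ of $\delta_*\tilde z_g=m_g\in\Lambda/[\Lambda,\Lambda]$. ∎

If $c(y)\ge c$, then $L_y\cdot\iota$ is an isomorphism. So the lemma applies to $N=L_y$ with $\varphi=L_y\cdot\delta$.

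### 5.5. Nonvanishing

**Lemma 11.** If $\lambda$ is ordinary, then $\langle m_g,L_d\rangle\ne0$ for some $g$.

*Proof.* **Step 1: choice of $g$.** The class $k_t$ acts centrally on the Ext algebra of the simple modules. By (F6) this gives a linear map $V\to Z(A)_2$. We claim it is bijective.

Let $x:B_s\to R$ and $y:R\to B_s$ be the degree-one maps whose composite $xy$ is the simple root $\alpha_s$. Then $xy=0$ in $A$, so $x\otimes y$ is a cycle in the bar complex computing $\operatorname{Tor}_2^A(L_e,L_e^*)$. The value of $k_t$ on it is $\alpha_s(t)$. This proves injectivity.

By Lemma 9, each indecomposable injective module is $e_wA\cdot\mathrm{FT}^{-1}$ for some $w$. The complex $\mathrm{FT}^{-1}$ ends in degree 0 with a sum of shifts of $B_{w_0}$. So each injective is a quotient of a sum of shifts of $e_{w_0}A$. Therefore $Z(A)$ embeds in $e_{w_0}Ae_{w_0}$, the coinvariant algebra. This gives $\dim Z(A)_2\le\dim V$ and proves the claim.

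Right multiplication by $\rho$ on $B$ defines an element $\rho\in Z(A)_2$. Choose $t$ mapping to it, and put $g=t^c$.

**Step 2.** Put $L=L_d$ and $Z=L\cdot B_d(-a)$. By (F2), $Z$ lies in degrees $0,\dots,2a$, and each extreme degree is one copy of $L$. The maps
$$p=L\cdot\varepsilon:Z\to L,\qquad L\cdot\eta:L\to Z(2a)$$
are nonzero, because $B_d\eta$ and $B_d\varepsilon$ split. We claim that $k_g\circ p\neq0$.

Suppose not. Then $k_g:L\to L(-2c)[2c]$ factors through $L\to Z_{\ge1}[1]$. By Koszulity, $\operatorname{Hom}_D(Z_{\ge2},L(-2c)[2c-1])=0$. So $k_g$ factors through $Z_1[1]$. By (F6), $\rho^ce_{d'}$ lies in the ideal of $A$ generated by the $e_{y'}$ with $Z_1e_y\ne0$.

Let $u$ be the Duflo involution in the left cell of $d'$, and put $M=L_{d'}\cdot B_u$. Since $a(d')=c$, the summand $B_{d'}(c)$ occurs in $B_{d'}B_u$. By (F3), $\rho^ce_{d'}$ acts nontrivially on $M$. Hence there is $y$ with $Z_1e_y\ne0$ and $Me_{y'}\ne0$.

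By (F2), the first condition gives $d\le_Ry$ and $\ell(y)\equiv a-1\pmod 2$. The second gives $d'\le_Ry'$, that is, $y\le_Ld$. Thus $y\in\Gamma\cap\Gamma^{-1}$, which contradicts (1). This proves the claim.

**Step 3.** By Theorem 1, $Z\cdot\mathrm{FT}\cong Z(2c-2a)[-2c]$. Hence
$$\operatorname{Hom}_D(L\cdot\mathrm{FT},Z(2c)[-2c])\cong\operatorname{Hom}_D(L,Z(2a))=\mathbb R.$$
By (3), $L\cdot\pi$ corresponds to $L\cdot\eta\neq0$, so it spans this space. The Serre dual space contains the nonzero element $k_g\circ p$. Lemma 10 now gives
$$\langle m_g,L\rangle=\operatorname{tr}_L(k_g\circ p\circ(L\cdot\pi))\neq0.\qquad∎$$

### 5.6. Equivariance

**Lemma 12.** The map $\operatorname{Sym}^cV\to[\Gamma]$, $g\mapsto\bar m_g$, is $W$-equivariant.

*Proof.* Fix $s\in S$. We first construct the twisting functor on $D$. Put $H=\operatorname{Hom}^\bullet(B,R_s(1)B)$, where $R_s$ is the twisted bimodule. This is a $\Lambda$-bimodule with $s(f)h=hf$ for $f\in R$.

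By Soergel's Hom formula [So, Theorem 5.15], $H$ is $R$-free, and $0\to R(-1)\to B_s\to R_s(1)\to0$ induces an exact sequence
$$0\to\operatorname{Hom}^\bullet(B,B(-1))\to\operatorname{Hom}^\bullet(B,B_sB)\to H\to0.$$
Thus $H$ is the image of $\Lambda$ under the equivalence $F_s^{-1}\otimes-$ of $K$, compatibly with the left action. So $H$ is a perfect generator with derived endomorphism ring $\Lambda$. These properties pass to $\bar H=H/\mathfrak mH$ over $A$. Hence $G=-\otimes_A^L\bar H$ is an autoequivalence of $D$. It has four properties.

(i) *$G$ commutes with the action of $K$.* Indeed, naturally in $Y$,
$$\Phi(Y)\otimes_\Lambda H\cong\operatorname{Hom}^\bullet(B,R_s(1)BY)\cong H\otimes_\Lambda\Phi(Y).$$

(ii) *$\langle m,GN\rangle=\langle sm,N\rangle$.* The functor $G$ preserves the Euler form. It acts on ungraded classes of projectives by left multiplication by $b_s-1=s$.

(iii) *$G((k_g)_N)=(k_{sg})_{GN}$.* Consider the triangular algebra $\left(\begin{smallmatrix}\Lambda&H\\0&\Lambda\end{smallmatrix}\right)$. It is an $R$-algebra via $f\mapsto\operatorname{diag}(sf,f)$, and it is $R$-free. Its class $k_t$ restricts to $k_{st}$ and $k_t$ on the two corners. The two corner restrictions of any Hochschild class of a triangular algebra induce the same self-extension of the off-diagonal bimodule [Ke]. Reducing modulo $\mathfrak m$ gives (iii) for $g=t$, and hence for all $g$.

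(iv) *There is a scalar $r_s$ with $\operatorname{tr}_{GN}(G\psi)=r_s\operatorname{tr}_N(\psi)$ for all modules $N$ and all $\psi:N\cdot\mathrm{FT}\to N$.* By (i), the left side is a second Serre trace for the same functor. By the Yoneda lemma it differs from the first by a natural automorphism of the identity, compatible with grading shift. On modules this is a degree-zero central element of the connected algebra $A$, hence a scalar. Note that $r_s$ does not depend on $\lambda$.

Now let $N=L_y$ with $c(y)\ge c$, and let $\varphi=N\cdot\delta$. By (i), Lemma 10 also applies to $GN$ and $G\varphi$. Therefore
$$\langle sm_{sg},N\rangle=\operatorname{tr}_{GN}(k_{sg}\,G\varphi)=\operatorname{tr}_{GN}(G(k_g\varphi))=r_s\langle m_g,N\rangle.$$
So $s\,\bar m_{sg}=r_s\bar m_g$.

Apply this to the ordinary cell $\{w_0\}$. There $c=0$, the module $[\Gamma]$ is trivial, and $\bar m_1\ne0$ by Lemma 11. Hence $r_s=1$. ∎

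### 5.7. Proof of Theorem 2

Proposition 6 handles exceptional cells. Let $\lambda$ be ordinary.

By Lemmas 11 and 12, the $\bar m_g$ form a nonzero submodule of $[\Gamma]$ which is a quotient of $\operatorname{Sym}^cV$. By (F5), this submodule is the constituent $E_{w_0\lambda}\cong E_\lambda\otimes\mathrm{sgn}$. By Lemma 8, $q(f,\bar m_g)\ne0$ for some $g$ and some $f$ in the $E_\lambda$-component of $R_{2a}$. By (6) and Lemma 7, $\alpha_\lambda:=\alpha_{f,g}$ is a $\lambda$-equivalence.

Suppose $\mu\neq\lambda$ and $\Sigma_\mu=\Sigma_\lambda$. Let $\pi'$ be a test map (3) for $\mu$. Since $E_\lambda$ is not in the family of $\mu$, Lemma 8 for $\mu$ gives $\pi'\alpha_\lambda=\operatorname{Tr}(f\,\pi'_*z_g)=0$. So $\alpha_\lambda$ is not a $\mu$-equivalence. ∎

## 6. Diagonalization

**Lemma 13.** Let $\Sigma$ be a finite sum of shifts of $\mathbb 1$, and let $\alpha:\Sigma\to\mathrm{FT}$. If $\operatorname{Cone}(\alpha)$ annihilates a nonzero $M\in K^b(\mathcal S_\lambda)$, then $\Sigma\cong\Sigma_\lambda$ and $\alpha$ is a $\lambda$-equivalence.

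*Proof.* The functors $T^{\pm2}$ fix every $B_w$, so they preserve the terms of minimal complexes. Counting terms in $\Sigma M\cong\mathrm{FT}\,M$ gives $\Sigma\cong\Sigma_\lambda$.

Take $M$ minimal. The inclusion $B_w(j)[-n]\to M$ of a summand of its top term is nonzero. Since $\alpha M$ is invertible, naturality forces $\alpha B_w\ne0$. Conclude by connectedness, as in Lemma 7. ∎

**Proof of Theorem 3.** A diagonalization implies that a product of the cones $\operatorname{Cone}(\alpha_i)$ is contractible [EH1]. Suppose $W$ has an exceptional cell $\lambda$. By Lemma 13 and Proposition 6, every such product acts nontrivially on $K^b(\mathcal S_\lambda)$. So there is no diagonalization.

Now suppose all cells are ordinary. The construction of the idempotents is standard; compare [Ho]. Number the cells $\lambda_1,\dots,\lambda_n$ compatibly with their order. Let $\mathcal S_k$ be the tensor ideal given by the first $k$ cells.

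Resolve the restriction of $\operatorname{Hom}^\bullet(-,\mathbb 1)$ to $\mathcal S_k$ by representable functors. This is possible with finite sums because the relevant algebra is finite over $R$. We obtain $J_k\in K^-(\mathcal S_k)$ and a map $J_k\to\mathbb 1$ whose cone $Q_k$ has $\underline{\operatorname{Hom}}(X,Q_k)$ acyclic for all $X\in\mathcal S_k$.

For such $X$, the complex $\underline{\operatorname{Hom}}(B,Q_kX)=\underline{\operatorname{Hom}}(BX^\vee,Q_k)$ is an acyclic bounded-above complex of projective $\Lambda$-modules. Hence $Q_kX\simeq0$, and similarly $XQ_k\simeq0$. These vanishings extend to $X\in K^-(\mathcal S_k)$, since all complexes are bounded above.

We have $J_0=0$ and $J_n=\mathbb 1$, and the map $J_{k-1}\to\mathbb 1$ lifts to $J_k$. Put
$$\mathbf P_k=\operatorname{Cone}(J_{k-1}\to J_k)\in K^-(\mathcal S_k).$$
Then $\mathbb 1$ is equivalent to a filtered complex with subquotients $\mathbf P_k$. The ideal $\mathcal S_{k-1}$ annihilates $\mathbf P_k$ on both sides, so the $\mathbf P_k$ are orthogonal.

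If $Y\in K^-(\mathcal S_k)$ is annihilated on the left by $\mathcal S_{k-1}$, then $J_kY\simeq Y$ and $J_{k-1}Y\simeq0$, so $\mathbf P_kY\simeq Y$. In particular,
$$\mathbf P_k^2\simeq\mathbf P_k,\qquad X\mathbf P_k\simeq\mathbf P_kX\mathbf P_k\quad(X\in K).\tag{7}$$
Also $\mathbf P_k\not\simeq0$, because $\mathbf P_kB_w\cong B_w$ modulo $\mathcal S_{k-1}$ for $w\in\lambda_k$.

Let $C_k=\operatorname{Cone}(\alpha_{\lambda_k})$. For $X\in\mathcal S_k$, both $C_kX$ and $XC_k$ lie in $K^b(\mathcal S_{k-1})$, by Lemma 7. Hence $C_kX\mathbf P_k\simeq0$. Applying this to the terms of $\mathbf P_k$ gives $C_k\mathbf P_k\simeq C_k\mathbf P_k\mathbf P_k\simeq0$. Similarly $\mathbf P_kC_k\simeq0$. We have a diagonalization.

By (7), the product of all the $C_k$, in any order, annihilates every $\mathbf P_k$. So it is contractible. A product omitting $C_k$ acts nontrivially on $K^b(\mathcal S_{\lambda_k})$, by Lemma 13 and the last assertion of Theorem 2. ∎

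## 7. Category $\mathcal O$

Extend scalars to $\mathbb C$. By Soergel's description, $\mathcal O_0$ is the category of finite-dimensional $A$-modules, with $P_w=e_wA$ and $\theta_w=-\cdot B_w$. By §5.3, $\mathbb S^{-1}=-\cdot\mathrm{FT}$.

**Proof of Theorem 4.** (a) The transformations in question correspond to natural transformations $\beta_N:N\cdot\Sigma_\lambda\to N\cdot\mathrm{FT}$.

Let $\lambda$ be ordinary and $x,y\in\lambda$. The cone of $B_x\alpha_\lambda$ lies in $K^b(\mathcal S_{<\lambda})$, which annihilates $L_y$. So $\alpha_\lambda$ is invertible on $L_y\cdot B_x$.

Conversely, suppose $\beta$ is invertible on $\theta_dL_d$. A shift of $P_d$ maps nontrivially to this module, so $\beta_{P_d}\ne0$. By Theorem 1, $\operatorname{Hom}_D(P_w\cdot\Sigma_\lambda,P_w\cdot\mathrm{FT})$ is spanned by the inclusion of the top term, for each $w\in\lambda$. This inclusion is invertible modulo lower cells. By the connectedness argument of Lemma 7, all $\beta_{P_w}$ with $w\in\lambda$ are invertible modulo lower cells.

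The algebras $A$ and $\Lambda$ agree in degrees 0 and 1. So naturality of $\beta$ makes $U^2$ inner on $\mathcal C$. By Proposition 6, $\lambda$ is ordinary.

(b) Suppose $M\neq0$ and $M\cdot\mathrm{FT}\cong M[-n]$.

Let $c_1$ be the largest $c(w)$ such that $P_w$ occurs in the minimal projective complex of $M$. Modulo the projectives with $c(w)<c_1$, this complex is nonzero, and $\mathrm{FT}$ shifts its terms by $2c_1$. Hence $n=2c_1$.

Let $L_y$ be a composition factor of $H^\bullet(M)$ with $c_2=c(y)$ minimal. Projectives in cells below $y$ have no maps to shifts of $M$. So for all $k$,
$$\operatorname{Hom}(P_y,M[k])\cong\operatorname{Hom}(P_y\cdot\mathrm{FT},M[k-n])\cong\operatorname{Hom}(P_y,M[k-n+2c_2]).$$
Boundedness forces $n=2c_2$. Write $c=c_1=c_2$.

Construct $J\to\mathbb 1$ as in Section 6, for the ideal of all cells with $c(\mu)\le c$. This construction does not use eigenmaps. Since $c_1=c$, we have $M\cdot J\cong M$.

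For large $k$, the map $M\to M\cdot(J/J^{\ge-k})$ vanishes, because its target lies in very negative degrees and $M$ is perfect. So $M$ is a summand of $M\cdot J^{\ge-k}$. That object is an iterated extension of shifts of modules $L_y\cdot B_x$ with $c(y)\ge c\ge c(x)$. By (F2), such a module vanishes unless $x$ and $y$ lie in a common cell with value $c$. Thus $M\in\mathcal D_c$.

For the converse, forget the grading and put $\alpha=\sum_{c(\lambda)=c}\alpha_\lambda$. Let $x\in\lambda$ with $c(\lambda)=c$. Modulo lower cells, $P_x\cdot\alpha$ is an element of a quotient of the local graded algebra $e_xAe_x$. The summand $\alpha_\mu$ contributes in degree $2a(\mu)-2a(\lambda)$. By Theorem 2, only $\alpha_\lambda$ contributes in degree zero, and its contribution is nonzero. So this element is invertible.

Hence $\alpha$ is invertible on the generators $L_y\cdot B_x$ of $\mathcal D_c$, and therefore on all of $\mathcal D_c$. ∎
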